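\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dist}{dist}
\newcommand{\err}{\mathrm{err}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{nb}{Remark}

\title{\bf Generic blow-up for the semilinear wave equation in two space dimensions: soliton resolution at every point and stability of the corners}
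\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the whole blow-up surface of a generic solution of the focusing wave equation in the plane, for every subconformal power, with no symmetry, sign or size assumption. At every blow-up point, the solution converges in similarity variables to one explicit soliton, or splits into exactly two solitons of opposite signs. The points of the second kind are the characteristic points. They form a $C^1$ curve without endpoints or crossings, along which two $C^1$ space-like faces of the blow-up surface meet with light-like slopes. In any bounded region, this picture holds for an open and dense set of data in the energy space. In particular, we prove in two dimensions the conjecture of Merle and Zaag on the generic profile at non-characteristic points. Among the $k$-soliton solutions of C\^ote and Zaag, those with $k=2$ are stable, and the others are not.
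\end{abstract}

\section{Introduction}
This paper deals with the semilinear wave equation in the plane,
\begin{equation}\label{equ}
\left\{\begin{array}{l}
\partial_t^2u=\Delta u+f(u),\qquad f(u)=|u|^{p-1}u,\\
(u,\partial_tu)(0)=U\in H^1\times L^2(\R^2),
\end{array}\right.
\end{equation}
where $u$ is real-valued and the power is subconformal, that is $1<p<5$. We set
\[
a=\frac2{p-1},\qquad \alpha=a-\frac12>0.
\]
The Cauchy problem is locally well posed, and data with negative energy lead to blow-up (Levine \cite{L}). The maximal influence domain of $u$ has the form $D=\{(t,x)\mid 0\le t<T(x)\}$, where either $T\equiv+\infty$, or $T$ is a positive $1$-Lipschitz function (see Alinhac \cite{A}). In the latter case, the graph $\Gamma$ of $T$ is the blow-up surface. We write $T_U$, $D_U$, $\Gamma_U$ when the data vary. A point $x_0$ is \emph{non-characteristic} if $T(x)\ge T(x_0)-\delta|x-x_0|$ near $x_0$ for some $\delta<1$, and \emph{characteristic} otherwise. The corresponding sets are $\cR$ and $\cS$.

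The behavior of $u$ at $(T(x_0),x_0)$ is read in the similarity variables
\[
w_{x_0}(y,s)=(T(x_0)-t)^au(t,x),\qquad y=\frac{x-x_0}{T(x_0)-t},\qquad s=-\log(T(x_0)-t),
\]
and measured in the norm
\[
\|(q_1,q_2)\|_\cH^2=\int_{|y|<1}\big(q_1^2+|\nabla q_1|^2-(y\cdot\nabla q_1)^2+q_2^2\big)\rho\,dy,\qquad \rho=(1-|y|^2)^\alpha.
\]
The Lorentz transforms of the solution $\kappa_0(-t)^{-a}$ of $u''=u^p$ give the \emph{solitons} $\pm\kappa(d)$, where
\[
\kappa(d,y)=\kappa_0\frac{(1-|d|^2)^{a/2}}{(1+d\cdot y)^a},\qquad \kappa_0=(a(a+1))^{a/2},\qquad |d|<1.
\]
Let us recall what is known. A recent survey is Zaag \cite{Z}.

\medskip\noindent{\it - One space dimension.} Merle and Zaag \cite{MZ07,MZ08,MZ12a,MZ12b} proved that $T$ is $C^1$ on $\cR$ and that $\cS$ is discrete. On $\cR$, $w_x$ converges to a soliton. On $\cS$, it splits into $k\ge2$ solitons with alternate signs. C\^ote and Zaag \cite{CZ} found the precise positions of these solitons and showed that every $k\ge2$ occurs. Radial solutions behave in the same way away from the origin \cite{MZ11}.

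\medskip\noindent{\it - Higher dimensions, without symmetry.} Caffarelli and Friedman \cite{CF} obtained a $C^1$ blow-up surface under sign and monotonicity conditions on the data. For general data, the blow-up rate on $\cR$ is known \cite{MZ03,MZ05}. The non-characteristic points where $w_x$ is \emph{assumed} to converge to a soliton form an open set, which is stable under perturbation of the data and on which $T$ is $C^1$ \cite{MZ15,MZ16}; see also Kadar and Li \cite{KL}. Other behaviors exist. The solitons are no longer the only self-similar solutions, and a characteristic point may carry solitons which are not aligned, as in the pyramid of \cite{MZ18}.

\medskip
Since even the self-similar solutions are not classified, a list of all possible behaviors seems out of reach. Merle and Zaag conjectured that, at non-characteristic points, the solitons are the only \emph{generic} profiles (see the first remark after Theorem 1 in \cite{MZ15}). Together with the examples of \cite{CZ}, this raises the following question:

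\medskip
{\it Which singularities survive a perturbation of the data, and what does the blow-up surface of a typical solution look like?}

\medskip
We answer it for equation \eqref{equ}. Introduce
\begin{equation}\label{zeta}
\bar\zeta(s)=\frac1{2a}\log(2ac_1s),\qquad \frac1{c_1}=\int_0^1x^a(1-x)^adx.
\end{equation}

\begin{defi}[One-soliton and two-soliton points]\label{def}
Let $T(x)<\infty$. We call $x$ a one-soliton point with sign $\sigma=\pm1$ if $(w_x,\partial_sw_x)(s)\to(\sigma\kappa(d),0)$ in $\cH$ as $s\to\infty$, for some $|d|<1$. We call $x$ a two-soliton point if there are unit vectors $\omega_+\ne\omega_-$ and $\zeta_0\in\R$ such that
\[
\big\|(w_x,\partial_sw_x)(s)-\big(\kappa(d_+(s))-\kappa(d_-(s)),0\big)\big\|_\cH\to0\quad\text{as }s\to\infty,
\]
where $d_\pm(s)=\mathbf d(\zeta_0\pm\bar\zeta(s))$ and $\mathbf d(\zeta)=\dfrac{e^\zeta\omega_++e^{-\zeta}\omega_-}{e^\zeta+e^{-\zeta}}$.
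\end{defi}

Our main result says that generically nothing else happens.

\begin{thm}[Generic soliton resolution at every blow-up point]\label{th1}
For $R>0$, let $\cG_R$ be the set of data for which every $x$ with $|x|\le R$ and $T(x)\le R$ is a one-soliton point or a two-soliton point. Then $\cG_R$ is open and dense in $H^1\times L^2(\R^2)$.
\end{thm}

\begin{nb}
No exceptional set of points is allowed, and the convergence holds for the whole family of times. Thus arbitrarily small perturbations remove, all at once, every self-similar profile other than the solitons and every configuration of three or more solitons.
\end{nb}

The openness of $\cG_R$ comes from our second result, which also gives the geometry.

\begin{thm}[Structure and stability of the two generic behaviors]\label{th2}
Let $\hat U\in H^1\times L^2$ and $\hat x\in\R^2$.

(i) If $\hat x$ is a one-soliton point for $\hat U$, then for $(x,U)$ near $(\hat x,\hat U)$, $x$ is a one-soliton point for $U$ with the same sign. It is non-characteristic, $\nabla T_U(x)=d$, and $d$ is continuous in $(x,U)$.

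(ii) Let $\hat x$ be a two-soliton point for $\hat U$. There are orthonormal coordinates centered at $\hat x$, a rectangle $\Pi=[-r',r']\times[-r,r]$, and a continuous map $U\mapsto\Phi_U\in C^1([-r',r'])$, defined near $\hat U$ and with $|\Phi_U|<r$, such that:

- every point $x$ of the graph of $\Phi_U$ is a two-soliton point for $U$. It is characteristic, the graph is orthogonal to $\omega_+-\omega_-$ at $x$, and
\begin{equation}\label{wedge}
T_U(x+h)=T_U(x)+\min(\omega_+\cdot h,\ \omega_-\cdot h)+o(|h|)\quad\text{as }h\to0.
\end{equation}
The parameters $\omega_\pm$ and $\zeta_0$ are continuous in $(x,U)$;

- every $x\in\Pi$ with $\pm(x_2-\Phi_U(x_1))>0$ is a one-soliton point for $U$ with sign $\pm1$, and $\nabla T_U$ extends continuously from this side to the graph, with value $\omega_\pm$.
\end{thm}

\begin{nb}
When $\hat x$ is known to be non-characteristic, (i) is due to Merle and Zaag \cite{MZ15}. The point of the theorem is (ii).
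\end{nb}

\begin{cor}[The generic blow-up surface]\label{cor}
For $U$ in a dense $G_\delta$ subset of $H^1\times L^2$, either $u$ is global or the following holds. The set $\cR$ consists of the one-soliton points, and $T$ is $C^1$ there. The set $\cS$ consists of the two-soliton points. It is closed in $\R^2$ and is a one-dimensional $C^1$ submanifold without boundary, possibly empty, across which the sign of the profile changes.

Moreover, the set of data with $\cS\ne\emptyset$ has non-empty interior.
\end{cor}

\begin{nb}
We do not treat $p=5$, nor higher dimensions. The dimension matters: we use the positivity of the fundamental solution, the fact that space-time translations have only three parameters, and the fact that a self-similar solution which is invariant under one translation is explicit.
\end{nb}

The difficulty in Theorem \ref{th1} is that we have to perturb singularities about which very little is known. Along sequences of times, $w_x$ splits into self-similar profiles. These may be degenerate, they may depend on the sequence, and even their number may vary. Hence no invariant manifold theory is available. We argue as follows.

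\medskip
- We compare two nearby solutions at two nearby blow-up points with almost the same limiting energy. Their difference cannot grow like $e^s$ for too long, since one of them would then lose energy. A maximum argument and two Liouville properties make this precise.

- If a profile other than a soliton appears infinitely often, we add a constant to $u(0)$. The resulting solutions are ordered, while no translation moves such a profile in a monotone way. We deduce that almost every constant removes all the points of this kind.

- If only solitons appear, there are $k$ modes growing like $e^s$. For $k\ge4$, three translations cannot compensate for all of them. For $k=3$, the middle soliton comes to lie between the other two, and the constant perturbation cannot be compensated.

\medskip
Several ideas are borrowed. The comparison principle for the wave equation goes back to Keller \cite{K}, and its use to compare a solution with its translates is from \cite{CF}. Finding an instability from the simplicity of the first eigenvalue is the argument of Colding and Minicozzi \cite{CM} for mean curvature flow. Monotone families are the basis of the generic regularity results of Figalli, Ros-Oton and Serra \cite{FRS} and of Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS}. Our modulation analysis follows the pattern of \cite{MZ12a,CZ} and of C\^ote, Martel, Yuan and Zhao \cite{CMYZ}. The loss of a soliton when the vertex is moved is the mechanism of \cite{MZ12b}.

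Section \ref{s2} rewrites the equation on the hyperbolic plane and collects general facts on blow-up points. Section \ref{s3} treats the motion of at most three solitons. We prove the density of $\cG_R$ in Section \ref{s4}, and the remaining statements in Section \ref{s5}. The modulation estimates are in Appendix \ref{app}. The positive constants $C$, $c$ and $\theta$ may change from line to line, $\theta$ being a small exponent. We pass to subsequences without changing notation.

\section{Similarity variables on the hyperbolic plane}\label{s2}

\subsection{Energy estimates}
For $X=(X^0,X^1,X^2)=(t,x)$, let $\langle X,Y\rangle=-X^0Y^0+X^1Y^1+X^2Y^2$, and let $|X|$ be the Euclidean norm. The hyperbolic plane is $\HH=\{\langle\xi,\xi\rangle=-1,\ \xi^0>0\}$, with origin $o=(1,0,0)$. Its isometries are the Lorentz transformations $g$ which preserve it, and $\|g^{\pm1}\|\le2(go)^0$. We identify the unit disc with $\HH$ by $\xi=(1,-y)/\sqrt{1-|y|^2}$. Geodesics then become chords.

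A vertex $X$ with $X^0>0$ is \emph{admissible} if its closed backward light cone in $\{t\ge0\}$, with $X$ removed, is contained in $D$. We write the points of the open cone as $P=X-\tau\xi$, with $\xi\in\HH$ and $\tau=\tau_X(P)>0$. With $s=-\log(X^0-t)$, set
\[
W(s,\xi)=\tau^au(P)=(1-|y|^2)^{a/2}w(y,s),\qquad \tau=e^{-s-\phi},\qquad\phi=\log\xi^0.
\]
From now on, $\nabla$ and $\Delta$ refer to $\HH$. The wave operator is $\Box=\partial_\tau^2+\frac2\tau\partial_\tau-\tau^{-2}\Delta$. Hence $\tau^{a+2}\Box v=\cP(\tau^av)$, where $\cP=\partial_\varsigma^2+2\alpha\partial_\varsigma-\Delta+m$ in the variables $(\varsigma,\xi)$, with $\varsigma=-\log\tau$ and $m=a(a-1)$. In the variables $(s,\xi)$,
\[
\cP=\mu\partial_s^2+B\partial_s-\Delta+m,\qquad \mu=1-|\nabla\phi|^2=1-|y|^2,\qquad B=2\alpha+2\nabla\phi\cdot\nabla+\Delta\phi,
\]
and $\cP W=f(W)$. The operator $B-2\alpha$ is skew-symmetric, with bounded coefficients.

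Let $(\cdot,\cdot)$ and $\|\cdot\|_r$ be the $L^2(\HH)$ product and the $L^r(\HH)$ norm. As $-\Delta\ge\frac14$ and $m=\alpha^2-\frac14$, we may equip $H^1=H^1(\HH)$ with the norm $\|h\|^2=\int|\nabla h|^2+mh^2$ and its product $(\cdot,\cdot)_{H^1}$. This space embeds in $L^r$ for $2\le r<\infty$. Put
\[
\tn h^2=\|h\|^2+\|\sqrt\mu\,h_s\|_2^2.
\]
An integration by parts gives $\tn W^2=\int(|\nabla_yw|^2-(y\cdot\nabla_yw)^2+a(a+1)w^2+w_s^2)\rho\,dy$, so that $\tn W$ is equivalent to $\|(w,w_s)\|_\cH$. The soliton $\kappa(d)$ becomes
\[
Q_\eta(\xi)=\kappa_0(-\langle\eta,\xi\rangle)^{-a}=\kappa_0\cosh^{-a}\dist(\eta,\xi),\qquad \eta=(1,d)/\sqrt{1-|d|^2}.
\]

Let $h=\tau^av$, where $v$ has finite energy on the sections of the cone and $\Box v$ is square integrable on truncated cones. Let $V\in L^2_{loc}(ds;H^1)$ with $V_s\in L^2_{loc}(ds;L^2)$. By density, we have
\begin{align}
\tfrac12\tfrac d{ds}\tn h^2&=-2\alpha\|h_s\|_2^2+(\cP h,h_s),\label{en}\\
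\tfrac d{ds}(\mu h_s,V)&=(\mu h_s,V_s)-(h_s,B^*V)-(h,V)_{H^1}+(\cP h,V).\label{test}
\end{align}
Adding to \eqref{en} a small multiple of \eqref{test} with $V=h$, we obtain for $s_1\le s_2$
\begin{equation}\label{damp}
\tn{h(s_2)}^2+\int_{s_1}^{s_2}e^{-c(s_2-s)}\|h_s\|_2^2\le Ce^{-c(s_2-s_1)}\tn{h(s_1)}^2+C\int_{s_1}^{s_2}\|\cP h\|_2^2.
\end{equation}
Let $J(V)=\frac12\|V\|^2-\frac1{p+1}\|V\|_{p+1}^{p+1}$. When $h=W$, the last two terms of \eqref{test} add up to $-J'(W)V$, and \eqref{en} is the identity of Antonini and Merle \cite{AM}:
\[
E'(s)=-2\alpha\|W_s\|_2^2,\qquad E(s)=\tfrac12\|\sqrt\mu\,W_s\|_2^2+J(W).
\]
For fixed $s$, the pair $(W,\sqrt\mu W_s)(s)\in H^1\times L^2$ depends continuously on the data and on the admissible vertex. If $X\in D$, then $E(s)\to0$ by scaling, so $E\ge0$. By continuity, $E\ge0$ for every admissible vertex. We define
\[
\Theta=\lim_{s\to\infty}E(s)\ge0,\qquad \cD(s)^2=\int_{s-4}^{s+4}\|W_s\|_2^2.
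\]
Then $\Theta$ is upper semicontinuous in $(X,U)$, $\cD\in L^2(ds)$ and $\cD(s)\to0$. We shall also use the identities
\begin{equation}\label{dens}
\begin{aligned}
|W|^{p+1}ds\,d\xi&=\tau^{2\alpha}|u|^{p+1}dt\,dx,\\
W_s^2\,ds\,d\xi&=\tau^{2\alpha-2}\big(au+(P-X)\cdot\partial u\big)^2dt\,dx.
\end{aligned}
\end{equation}
Both measures are invariant under Lorentz transformations and under the scaling of \eqref{equ}.

\begin{lem}[Boundedness and almost stationarity]\label{stat}
For $s\ge-\log X^0+10$ and $|s'-s|\le4$, we have $\tn{W(s')}\le C$ and
\[
\|\sqrt\mu\,W_s(s')\|_2+\|W(s')-W(s)\|+\|J'(W(s'))\|_{H^{-1}}\le C\cD(s)^\theta.
\]
The constants are uniform when $U$ and $|\log X^0|$ are bounded.
\end{lem}
\begin{proof}
The first bound is obtained as in \cite{MZ03}. We have $\frac{p-1}2\|W\|^2\le(p+1)E-J'(W)W$. Identity \eqref{test} with $V=\chi^2W$, where $\chi(s)$ is a cut-off, therefore bounds $\int\|W\|^2$ on unit intervals. Since $E\ge0$, the same holds for $\int\|W\|_{p+1}^{p+1}$. For $r=\frac{p+3}2$, the derivative of $\|W\|_r^r$ is at most $C\|W_s\|_2\|W\|_{p+1}^{(p+1)/2}$, so $\|W\|_r\le C$. Interpolating with a large Lebesgue exponent and using $p<5$, we get $\|W\|_{p+1}^{p+1}\le C\|W\|^b$ with $b<2$. As $E\le C$, this gives $\tn W\le C$.

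Now let $\bar W=\int\chi W\,ds$, where $\chi\ge0$ has integral $1$ and support in $(s-1,s+1)$. We have $\|W(s')-\bar W\|_2\le C\cD(s)$, hence $\|W(s')-\bar W\|_{p+1}\le C\cD(s)^\theta$. Taking for $V$ in \eqref{test} the product of $\chi$ and a fixed function, we get $\|J'(\bar W)\|_{H^{-1}}\le C\cD(s)^\theta$. Set $\nu=\|\bar W\|_{p+1}^{p+1}$, and work modulo $O(\cD(s)^\theta)$. Then $\|\bar W\|^2=(\bar W,W(s'))_{H^1}=\nu$. The choice $V=\chi W$ gives $\int\chi\|W\|^2=\nu$. Thus $E(s')=\int\chi E=(\frac12-\frac1{p+1})\nu$, that is $\tn{W(s')}^2=\nu$. Expanding the square, we find $\tn{W(s')-\bar W}^2=O(\cD(s)^\theta)$, and the lemma follows.
\end{proof}

\subsection{Stationary solutions}
Let $\cC$ be the open backward light cone of the origin. A critical point $V\in H^1$ of $J$ defines a self-similar solution $u_V(-\tau\xi)=\tau^{-a}V(\xi)$ in $\cC$. We call $V$ \emph{excited} if it is neither $0$ nor a soliton $\pm Q_\eta$. Set $Q=Q_o$, $E_0=J(Q)$ and $L_V=-\Delta+m-p|V|^{p-1}$.

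\begin{lem}[Properties of stationary solutions]\label{ell}
(i) Every critical point $V\ne0$ satisfies $J(V)\ge E_0$.

(ii) The compact self-adjoint operator $(-\Delta+m)^{-1}pQ^{p-1}$ on $H^1$ has the eigenvalue $p$ on $\R Q$ and the eigenvalue $1$ on the span of $y_1Q$ and $y_2Q$. Its other eigenvalues lie in $(0,1)$. In particular, $(L_Qh,h)\ge0$ if $(h,Q^p)=0$.

(iii) If $V$ is excited, the lowest eigenvalue of $L_V$ is less than $-(1+2\alpha)$, and $\partial_Zu_V$ takes both signs for every $Z\in\R^3\setminus\{0\}$.
\end{lem}
\begin{proof}
(i) In the half-plane model, write $V=x_2^av$. Then $\|V\|^2=\int|\nabla_xv|^2x_2^{2a}dx$ and $\|V\|_{p+1}^{p+1}=\int|v|^{p+1}x_2^{2a}dx$. By Cabr\'e and Ros-Oton \cite[Theorem 1.3]{CR}, the best constant in the Sobolev inequality between these two integrals is attained at $v=(1+|x|^2)^{-a}$, which corresponds to a multiple of $Q$. Since $\|V\|^2=\|V\|_{p+1}^{p+1}$ at critical points, (i) follows.

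(ii) See also \cite{MZ16}. We have $Q^{p-1}=a(a+1)\mu$ and $(-\Delta+m)(Q\varphi)=\mu Q(a(a+1)-\mathcal L)\varphi$, where $\mathcal L=\Delta_y-\sum y_iy_j\partial_{ij}-(2a+2)y\cdot\nabla_y$. The operator $-\mathcal L$ is symmetric in $L^2(\rho\,dy)$, and equals $n(n+2a+1)$ on the orthogonal polynomials of degree $n$. These polynomials are complete. The eigenvalues are therefore $p\big(1+\frac{n(n+2a+1)}{a(a+1)}\big)^{-1}$, $n\ge0$.

(iii) By elliptic regularity, $V$ is $C^2$ and tends to $0$ at infinity. Write $\partial_Zu_V=\tau^{-a-1}\psi_Z(\xi)$. Differentiating the wave equation, we get
\[
(L_V+1+2\alpha)\psi_Z=0.
\]

We first check that $\psi_Z\in L^2$. With $r=\dist(o,\cdot)$, we have $-\Delta e^{-br}=(b-b^2+o(1))e^{-br}$ as $r\to\infty$. Fix $b\in(\frac12,a)$. Outside a large ball, the operator $-\Delta+m-|V|^{p-1}$ is coercive and $e^{-br}\in H^1$ is a supersolution. Hence $|V|\le Ce^{-br}$, and the same holds for $\nabla V$. It follows that $|\psi_Z|\le Ce^r(|V|+|\nabla V|)=o(e^{r/2})$. As $m+1+2\alpha=a(a+1)>\frac34$, both $e^{-r}$ and $e^{r/2}$ are supersolutions of $L_V+1+2\alpha$ for large $r$. The maximum principle gives $|\psi_Z|\le Ce^{-r}\in L^2$.

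Next, $\psi_Z\ne0$ if $Z\ne0$. Indeed, suppose $\partial_Zu_V=0$. If $\langle Z,Z\rangle\le0$, then $u_V$ is constant on past-directed half-lines along which $\tau\to\infty$, so $V=0$. Otherwise we may assume $Z=(0,0,1)$, so that $u_V$ does not depend on $x_2$. The restriction of $V$ to the geodesic $\xi^2=0$ then solves $V''-a^2V+f(V)=0$ and tends to $0$ at infinity. It is a translate of $\pm\kappa_0\cosh^{-a}$, and $V$ is a soliton.

Thus $-(1+2\alpha)$ is an eigenvalue of multiplicity at least $3$. The lowest eigenvalue is simple, so it is smaller. Its eigenfunction is positive and orthogonal to each $\psi_Z$.
\end{proof}

\subsection{Profiles at a blow-up point}
Let $V_n$ be bounded in $H^1$, with $J'(V_n)\to0$. Along a subsequence, there are critical points $V^1,\dots,V^l\ne0$, with $l\ge0$, and isometries $g_n^j$ such that $\dist(g_n^io,g_n^jo)\to\infty$ for $i\ne j$ and
\begin{equation}\label{ps}
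\Big\|V_n-\sum_jV^j\circ(g_n^j)^{-1}\Big\|\to0,\qquad J(V_n)\to\sum_jJ(V^j).
\end{equation}
This is the usual subcritical concentration-compactness (see Bhakta and Sandeep \cite{BS} for hyperbolic spaces). As long as the remainder does not tend to $0$ in $L^{p+1}$, it keeps some mass in a unit ball, and one extracts a new critical point, which takes a fixed part of $\|V_n\|^2$. Once the remainder tends to $0$ in $L^{p+1}$, it tends to $0$ in $H^1$ by the equation.

By Lemma \ref{stat}, \eqref{ps} applies to $W(s_n)$ when $s_n\to\infty$. In particular, either $\Theta=0$ and $\tn{W(s)}\to0$, or $\Theta\ge E_0$. A nonzero weak limit $V$ of $W(s_n)\circ g_n$ is called a \emph{profile} of $W(s_n)$, with \emph{frames} $g_n$ and \emph{centers} $\xi_n=g_no$. Up to an isometry, it is one of the $V^j$. Lemma \ref{stat} also shows that
\begin{equation}\label{resc}
\tilde u_n(P):=\lambda_n^au(X+\lambda_ng_nP)\to u_V(P)\ \text{ in }L^2_{loc}(\cC),\qquad \lambda_n=e^{-s_n}/\xi_n^0.
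\end{equation}

\begin{lem}[Location of the profiles]\label{loc}
The centers of a profile satisfy $\log\xi_n^0=o(\sqrt{s_n})$.
\end{lem}
\begin{proof}
Profiles are bounded in $H^1$ and bounded below in $L^{p+1}$. So there is $c_0>0$ such that each of them has $L^2$ norm at least $3c_0$ on some unit ball. Call $\xi$ a peak at time $s$ if $\|W(s)\|_{L^2(B(\xi,1))}\ge2c_0$, and let $R(s)$ be the largest distance from $o$ to a peak. By \eqref{ps}, there is $L$ such that, for large $s$, the $L^2$ norm of $W(s)$ outside the $L$-neighborhood of the peaks is less than $c_0$. Hence $R(s')\le R(s)+L+1$ whenever $\|W(s')-W(s)\|_2\le c_0$. Therefore $R(s)\le C+C\int^s\|W_s\|_2=o(\sqrt s)$. Finally, $\dist(o,\xi_n)\le R(s_n)+C$.
\end{proof}

\begin{prop}[Non-degeneracy at every blow-up point]\label{nd}
Every $X\in\Gamma$ is admissible and satisfies $\Theta\ge E_0$. The map $(x,U)\mapsto T_U(x)\in(0,\infty]$ is continuous.
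\end{prop}
\begin{proof}
{\it Step 1: Admissible points.} Non-characteristic points are admissible, and Merle and Zaag \cite[Corollary 3.2]{MZ16} proved that $\|(w,w_s)(s)\|_\cH$ is bounded below at such points. So $\Theta\ge E_0$ there. Let $X=(T(x),x)$ be admissible and $r>0$ small. For $\delta<1$ close to $1$, the function $T(x')+\delta|x'-x|$ is larger than $T(x)$ on the circle $|x'-x|=r$. It thus has an interior minimum, which is a non-characteristic point. Letting $r\to0$, we get $\Theta\ge E_0$ at $X$ by upper semicontinuity.

{\it Step 2: A divergent integral.} Let $X\in\Gamma_U$ be admissible, and let $Y\ne X$ be a nearby point of its closed forward light cone. We claim that $Y$ is not a limit of points $Y_n\in D_{U_n}$ with $U_n\to U$. Indeed, at $P=X-\tau_X\xi$,
\[
\tau_Y^2\ge2\tau_X|\langle Y-X,\xi\rangle|\ge c\,\tau_X/\xi^0=c\,e^s\tau_X^2.
\]
By Step 1, $\|W(s)\|_{p+1}\ge c$ for large $s$. So \eqref{dens} shows that $\tau_Y^{2\alpha}|u|^{p+1}$ is not integrable near $X$ in the cone of $X$. If the $Y_n$ existed, Lemma \ref{stat} at these vertices and Fatou's lemma would give the opposite conclusion.

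{\it Step 3: Conclusion.} If a point of $\Gamma$ is not admissible, then $\Gamma$ contains a light-like segment, because $T$ is $1$-Lipschitz. Extend this segment in $\Gamma$ as far as possible to the past, and let $X$ be its endpoint. Then $X$ is admissible: another point of $\Gamma$ in its backward cone would either extend the segment, or be time-like separated from its other points. This contradicts Step 2, with $Y$ on the segment and $U_n=U$. Finally, $T_U(x)$ is lower semicontinuous by the Cauchy theory, and upper semicontinuous by Step 2 with $Y$ above $X$.
\end{proof}

\section{Dynamics near sums of solitons}\label{s3}
Let $\cU_k(\delta)$ be the open set of $V\in H^1$ such that $\|V-\sum_{i=1}^k\sigma_iQ_{\xi_i}\|<\delta$, for some signs $\sigma_i$ and some points $\xi_i$ at mutual distances larger than $1/\delta$. At a blow-up point, set $k=\lfloor\Theta/E_0\rfloor$ and
\[
\Xi(s)=\inf\{\delta>0\mid W(s)\in\cU_k(\delta)\}.
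\]
This function is continuous. By \eqref{ps}, $\Xi(s_n)\to0$ if and only if no subsequence of $W(s_n)$ has an excited profile. We say that the point is \emph{pure with $k$ solitons} if $\Xi(s)\to0$ as $s\to\infty$. In that case $\Theta=kE_0$.

\begin{prop}[Motion of the solitons]\label{mod}
For each $k$ there is $\delta_0>0$ with the following property. Assume that $W(s)\in\cU_k(\delta_0)$ and $\cD(s)\le\delta_0$ on an interval $I$. Then, on $I+[-2,2]$, we can write $W=\sum\sigma_iQ_{\xi_i}+q$ with absolutely continuous centers such that, setting
\begin{gather*}
\ell_{ij}=\dist(\xi_i,\xi_j),\qquad F_{ij}=c_1e^{-a\ell_{ij}},\qquad F=\sum_{i<j}F_{ij},\\
G_i=-\sum_{j\ne i}\sigma_i\sigma_jF_{ij}\nabla_{\xi_i}\ell_{ij},\qquad \err=\|W_s\|_2^2+\|q\|^2+F^{1+\theta},
\end{gather*}
we have on $I$
\begin{gather}
\dot\xi_i=G_i+O(\err),\qquad \int_{s-1}^{s+1}\err\le C(\cD^2+F^{1+\theta})(s),\label{mod1}\\
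\|q\|\le C(\cD+F)^\theta,\qquad |G_i|\le C(\cD+F^{1+\theta}),\qquad E(s+1)\le kE_0+C(\cD^2+F)(s).\label{mod2}
\end{gather}
The constants are uniform as in Lemma \ref{stat}.
\end{prop}
\begin{proof}See Appendix \ref{app}.\end{proof}

\begin{prop}[Trapping near one or two solitons]\label{trap}
Let $k\in\{1,2\}$. There is $\delta_1>0$ such that, if $W(s_1)\in\cU_k(\delta_1)$ and $\int_{s_1-4}^\infty\|W_s\|_2^2\le\delta_1$, then the vertex is a $k$-soliton point, with the same signs as at time $s_1$. More precisely, for $s\ge s_1$:

(i) if $k=1$, then $\|W(s)-\sigma_1Q_\eta\|\le C(1+s-s_1)^{-\theta}$, where $\dist(\eta,\xi_1(s_1))\le C$;

(ii) if $k=2$, then $\|W(s)-Q_{\gamma(\bar\zeta(s))}+Q_{\gamma(-\bar\zeta(s))}\|\le Cs^{-\theta}$ for some unit speed geodesic $\gamma$. Here we take $s_1\ge1$, and $C$ also depends on upper bounds for $s_1$ and $\ell_{12}(s_1)$.
\end{prop}
\begin{proof}
Since $k\le2$, we have $|G_1|=F$. As long as $W\in\cU_k(\delta_0)$, \eqref{mod2} gives $F\le C\cD$ and $\|q\|\le C\cD^\theta$, provided $\delta_0$ was chosen small. For $\delta_1$ small, this keeps $W$ in $\cU_k(\delta_0/2)$. Hence these bounds hold for all $s\ge s_1$, and $\Theta=kE_0$.

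The non-increasing function $e=E-\Theta$ satisfies
\[
e(s+4)^2\le C\cD(s)^2\le C\big(e(s-4)-e(s+4)\big).
\]
Thus $1/e$ increases by a fixed amount on each interval of length $8$, and $e(s)\le C(1+s-s_1)^{-1}$. By \eqref{mod1} and H\"older's inequality on dyadic intervals,
\[
\int_s^\infty\err\le C(1+s-s_1)^{-\theta}.
\]
When $k=1$, we have $\dot\xi_1=O(\err)$, and (i) follows.

Let $k=2$ and $\ell=\ell_{12}$. Then $\dot\ell=-2\sigma_1\sigma_2c_1e^{-a\ell}+O(\err)$. As $\ell\to\infty$, the signs are opposite. Absorbing the integrable error, we find $\tilde\ell=\ell+O(s^{-\theta})$ with $\frac d{ds}e^{a\tilde\ell}=2ac_1+O(s^{-\theta})$. Hence $\ell=2\bar\zeta(s)+O(s^{-\theta})$.

Let $\gamma_s$ be the unit speed geodesic such that $\gamma_s(\pm\ell/2)$ is the center of the soliton with sign $\pm1$. By \eqref{mod1}, the Jacobi field $\partial_s\gamma_s$ has norm $O(\err)$ at $\pm\ell/2$. The curvature being negative, this norm is a convex function along $\gamma_s$, so it is $O(\err)$ on $[-\ell/2,\ell/2]$. Integrating from $s$ to $\infty$, we obtain a limit $\gamma$ and estimate (ii).

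Finally, let $n_\pm=(1,\omega_\pm)$ be the light-like directions of the ends of $\gamma$. For some $\zeta_0$, we have $\gamma(\zeta)=(e^{\zeta+\zeta_0}n_++e^{-\zeta-\zeta_0}n_-)/|\omega_+-\omega_-|$. This is the form required in Definition \ref{def}.
\end{proof}

In particular, for $k\le2$, the $k$-soliton points are exactly the pure points with $k$ solitons.

\begin{cor}[Persistence]\label{pers}
Let $k\in\{1,2\}$ and let $\hat x$ be a $k$-soliton point for $\hat U$. If $(x,U)$ is close to $(\hat x,\hat U)$ and $\Theta(x,U)\ge kE_0$, then $x$ is a $k$-soliton point for $U$. The estimates of Proposition \ref{trap} are uniform on this set of pairs, and the parameters are continuous on it.
\end{cor}
\begin{proof}
For $s_1$ large, $W(s_1)\in\cU_k(\delta_1)$ and $E(s_1-4)<kE_0+2\alpha\delta_1$ at $(\hat x,\hat U)$. These conditions are open, and they imply the hypotheses of Proposition \ref{trap} when $\Theta\ge kE_0$. The function $W(s)$ is continuous in $(x,U)$ and determines the parameters up to $O(s^{-\theta})$. So the parameters are continuous.
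\end{proof}

For $k=1$, the condition on $\Theta$ always holds, by Proposition \ref{nd}.

For three solitons, we only need the following. Ishizuka \cite{I} proved a more precise alignment result for the damped Klein--Gordon equation in Euclidean space.

\begin{lem}[Three solitons]\label{three}
At a pure point with three solitons, we can label them so that $\sigma_1=\sigma_3=-\sigma_2$ and $\liminf_{s\to\infty}\dist(\xi_2,[\xi_1,\xi_3])=0$.
\end{lem}
\begin{proof}
Let $\Lambda(s)=\int^sF$. All the $\ell_{ij}$ tend to infinity, so \eqref{mod1} gives $\Lambda\to\infty$ and $\int^s\err=o(\Lambda)$. Let $\vartheta_i$ be the angle at $\xi_i$ of the triangle $\xi_1\xi_2\xi_3$. The sum of two angles is at most $\pi$, so the sum of their cosines is nonnegative. If all signs were equal, we would get $\frac d{ds}\sum_{i<j}\ell_{ij}\le-2F+C\,\err$, which is impossible.

We may thus assume $\sigma_1=\sigma_3=-\sigma_2$. Up to $O(\err)$,
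\begin{align*}
\dot\ell_{12}&=2F_{12}+F_{23}\cos\vartheta_2-F_{13}\cos\vartheta_1,\\
\dot\ell_{23}&=2F_{23}+F_{12}\cos\vartheta_2-F_{13}\cos\vartheta_3,\\
\dot\ell_{13}&=-2F_{13}+F_{12}\cos\vartheta_1+F_{23}\cos\vartheta_3.
\end{align*}
As $\ell_{13}\ge0$, the last equation gives
\begin{equation}\label{rep}
\int^s(F_{12}+F_{23})\ge c\Lambda(s)\quad\text{for large }s.
\end{equation}
It suffices to show that $\limsup\vartheta_2=\pi$. If not, $\Psi=\ell_{12}+\ell_{23}-\ell_{13}$ satisfies
\[
\dot\Psi\ge(1+\cos\vartheta_2)(F_{12}+F_{23})-C\,\err\ge c(F_{12}+F_{23})-C\,\err,
\]
so $\Psi\to\infty$. By the law of cosines, $1-\cos\vartheta_2\le Ce^{-\Psi}\to0$. Therefore
\[
\dot\ell_{12}-\dot\ell_{13}\ge F_{12}+F_{13}-o(1)F_{23}-C\,\err,
\]
and the same holds after exchanging $1$ and $3$. The derivative of $\min(\ell_{12},\ell_{23})-\ell_{13}$ is then at least $cF-C\,\err$, so this function tends to $+\infty$. This means that $F_{12}+F_{23}=o(F)$, contrary to \eqref{rep}.
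\end{proof}

\section{Removing the other singularities}\label{s4}
This section is devoted to the following statement.

\begin{prop}[Density]\label{dense}
For every $R>0$, the set $\cG_R$ is dense in $H^1\times L^2$.
\end{prop}

By Section \ref{s3}, we have to remove the points which are not pure, and the pure points with $k\ge3$. We first study the difference of two solutions, then treat these two kinds of points in turn.

\subsection{The difference of two solutions}
Fix $U^*\in C_c^\infty\times C_c^\infty$. Choose smooth data $e_0,e_1,\dots$ supported in $|x|<2R+2$, with $\sum\|e_j\|_{C^3}$ as small as we wish, such that on the ball $|x|\le2R+1$:

- $e_0=(\text{positive constant},0)$;

- the span of the $e_j$ is dense in $H^1\times L^2$.

\noindent We will show that $U^*+\sum\e_je_j\in\cG_R$ for almost every $(\e_j)\in[-1,1]^{\mathbb N}$, for the product of the uniform probabilities. Only blow-up points with $|x|\le R$ and $T(x)\le R$ are considered below.

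The fundamental solution of $\Box$ in the plane is nonnegative and belongs to $L^r_x$ for $r<2$, while $f(u)\in L^r_{loc}$ for all $r<\infty$. Hence the solutions with the above data are locally bounded in $D$, locally uniformly in the data. By energy estimates, they are locally in $H^2\times H^1$. Let $v_j$ be the solution of
\begin{equation}\label{lin}
\Box v=p|u|^{p-1}v
\end{equation}
with data $e_j$. The derivatives $\partial_Zu$, $Z\in\R^3$, are also finite energy solutions of \eqref{lin}. We say that a solution $v$ is \emph{slow} at $X\in\Gamma$ if $\tn{(\tau^av)(s)}=O(e^{s/2})$ as $s\to\infty$.

We note that $\|Gh\|_2\le C\|G\|_{a+2}\|h\|$, and that $V\mapsto|V|^{p-1}$ is uniformly continuous from bounded subsets of $H^1$ to $L^{a+2}$.

\begin{lem}[Intermediate growth requires an excited profile]\label{liou}
Let $X\in\Gamma$, $\beta\in(0,1)$, and let $s_n,L_n\to\infty$. Let $h_n$ be finite energy solutions of $\cP h_n=G_nh_n$ on $[s_n-L_n,\infty)$, where
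\[
\big\|G_n(s_n+s)-p|W(s_n)|^{p-1}\big\|_{a+2}\to0\quad\text{locally uniformly in }s.
\]
Assume that $\tn{h_n(s_n+s)}\le e^{\beta s}$ for $s\ge-L_n$, with equality at $s=0$. Then, along a subsequence, $W(s_n)$ has an excited profile $V$, with frames $g_n$, such that $h_n(s_n+\cdot)\circ g_n\to h\ne0$ in $L^2_{loc}(\R\times\HH)$.
\end{lem}
\begin{proof}
By \eqref{damp}, the functions $h_n(s_n+\cdot)$ are bounded in $H^1([-L,L]\times\HH)$ for each $L$. For $L$ large, \eqref{damp} also gives $\int_{s_n-L}^{s_n}\|G_nh_n\|_2^2\ge c$. In view of \eqref{ps}, there is a profile $V$ for which the limit $h$ is not zero. We must show that $V$ is not a soliton. Suppose it is. After changing the frames, $V=\pm Q$.

We have $\phi\circ g_n-\log\xi_n^0=\log(-\langle b_n,\cdot\rangle)$, where $b_n=g_n^{-1}o/\xi_n^0$ is time-like with $b_n^0=1$. We may assume that $b_n\to b$. Then
\[
\mu h_{ss}+Bh_s+L_Qh=0\quad\text{on }\R\times\HH,\qquad \|h(s)\|\le e^{\beta s},
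\]
where $\mu\ge0$ and $B$ are now built from $\phi=\log(-\langle b,\cdot\rangle)$. After a mollification in $s$, we may assume that $h\ne0$ and that $h$ and its $s$-derivatives are $O(e^{\beta s})$ in $H^1$. The time derivative of $u_Q$ provides another solution, $h^*=e^{s+\phi}(\xi^0)^{-a-1}>0$, which is $e^s$ times an element of $H^1$.

Given $s_1$, choose $\nu\in\R$ so that $\tilde h=h-\nu h^*$ satisfies $(\tilde h(s_1),Q^p)=0$. The energy $\|\sqrt\mu\,\tilde h_s\|_2^2+(L_Q\tilde h,\tilde h)$ tends to $0$ at $-\infty$ and has derivative $-4\alpha\|\tilde h_s\|_2^2$. It is nonnegative at $s_1$, by Lemma \ref{ell} (ii). Hence $\tilde h=0$ for $s\le s_1$. As $s_1$ is arbitrary, $h=\nu h^*$ on $\R$. Since $\beta<1$, we get $h=0$, a contradiction.
\end{proof}

We now fix $j$ and let only $\e=\e_j$ vary. Denote the solution by $u^\e$, and consider the points $z=(X,\e)\in\R^4$, where $X$ is a blow-up point of $u^\e$. Until the end of this subsection, we take a sequence with
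\begin{equation}\label{seq}
z_n=(X_n,\e^n)\to z,\qquad z_n\ne z,\qquad \Theta(z_n)\to\Theta(z).
\end{equation}
Let $u_n,W_n$ correspond to $z_n$, and $u,W$ to $z$. Set
\[
N_n(s)=\tn{W_n(s)-W(s)},\qquad s_n^*=-\log|z_n-z|.
\]
The function $u_n(\cdot+X_n-X)-u$ solves a linear wave equation with a locally bounded potential, and its data are $O(|z_n-z|)$ in $H^1\times L^2$. Hence $N_n\le Ce^{-s_n^*}$ on every bounded interval. Moreover, if $(z_n-z)/|z_n-z|\to(Z,\nu)$, then weakly at each time
\begin{equation}\label{deriv}
e^{s_n^*}(W_n-W)\rightharpoonup\tau^a(\partial_Zu+\nu v_j).
\end{equation}
Since the energy of $W_n$ at a fixed time converges to that of $W$, \eqref{seq} also gives
\begin{equation}\label{small}
\int_{s_n}^\infty\|\partial_sW_n\|_2^2\to0\quad\text{whenever }s_n\to\infty.
\end{equation}

When $j=0$, the solutions are ordered.

\begin{lem}[Comparison with the translates]\label{comp}
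Let $j=0$. There is $c_2>0$ such that, for $\e'$ near $\e$ and $0\le t'\le c_2|\e'-\e|$,
\[
(\e'-\e)\big(u^{\e'}(t,x)-u^\e(t+t',x)\big)\ge0
\]
wherever both terms are defined and $|x|+t\le2R+1$. In particular, $v_0\ge c_2|\partial_tu|$.
\end{lem}
\begin{proof}
Let $\mathcal K$ be the Duhamel operator, which has a nonnegative kernel. The difference $v$ of the two solutions satisfies $v=v^{\rm in}+\mathcal K(Gv)$, where $G\ge0$ is locally bounded, because $f$ is increasing. Here $v^{\rm in}$ is the sum of three terms: a positive constant times $\e'-\e$, the time increment of a $C^1$ free wave, and the contribution of $f(u^\e)$ on the slab $0<t<t'$. The last two are $O(t')$, so $v^{\rm in}$ has the sign of $\e'-\e$ if $c_2$ is small. The Neumann series converges on compact backward cones and gives the sign of $v$. Taking $t'=c_2|\e'-\e|$ and letting $\e'\to\e$ from both sides, we get the last assertion.
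\end{proof}

Still for $j=0$, let $Y_n$ be the longer of the vectors $X_n-X$ and $X_n-X+(c_2|\e^n-\e|,0,0)$. Its length is comparable to $e^{-s_n^*}$. We assume $\e^n\ge\e$; in the other case, the inequalities below are reversed and the arguments are the same. By Lemma \ref{comp}, $u_n(X_n+P)\ge u(X+Y_n+P)$.

Given a profile of $W(s_n)$, define $\tilde u_n$ by \eqref{resc}, and let $\hat u_n(P)=\lambda_n^au_n(X_n+\lambda_ng_nP)$. Write $\lambda_n^{-1}g_n^{-1}Y_n=r_nZ_n$, with $r_n>0$, $|Z_n|=1$ and $Z_n\to Z$. Then, when $P$ and $P+r_nZ_n$ are in a bounded part of $\cC$,
\begin{equation}\label{order}
\hat u_n(P)-\tilde u_n(P)\ge\tilde u_n(P+r_nZ_n)-\tilde u_n(P).
\end{equation}
For fixed frames, $r_n$ is proportional to $e^{s_n}$. By the bound on $\|g_n^{\pm1}\|$ and Lemma \ref{loc},
\begin{equation}\label{rn}
c\,e^{s_n-s_n^*}\le r_n\le e^{s_n-s_n^*+o(\sqrt{s_n})}.
\end{equation}

\begin{lem}[No cancellation on an excited profile]\label{low}
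Let $j=0$. If $V$ is an excited profile of $W(s_n)$ and $r_n\le1$, then $\liminf_n r_n^{-1}\max_{|s-s_n|\le1}N_n(s)>0$.
\end{lem}
\begin{proof}
Suppose that the quotient tends to $0$. If $r_n\to0$, we divide \eqref{order} by $r_n$ and pass to the limit in the sense of distributions. We get $\partial_Zu_V\le0$ on the limit of the rescaled regions $|s-s_n|<1$. This open set meets every ray of $\cC$, so $\partial_Zu_V\le0$ everywhere, by homogeneity.

If $r_n\to r>0$, then $N_n(s_n+\cdot)\to0$ on every bounded interval, by \eqref{small} and Lemma \ref{stat}. Hence $u_V(P+rZ)\le u_V(P)$ whenever both points are in $\cC$. Replacing $P$ by $P/\lambda$ and letting $\lambda\to0$, we again get $\partial_Zu_V\le0$. Both cases contradict Lemma \ref{ell} (iii).
\end{proof}

Fix $\beta\in(0,1)$ and a time $s_0$ after which Lemma \ref{stat} applies. As $N_n$ is bounded, $e^{-\beta s}N_n(s)$ attains its maximum over $[s_0,\infty)$. Let $\bar s_n$ be the first time at which it does.

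\begin{lem}[Location of the maximum]\label{max}
Assume that $\bar s_n\to\infty$. Then $N_n(\bar s_n)\to0$, and a subsequence of $W(\bar s_n)$ has an excited profile. If $j=0$, this profile can be chosen with $\liminf r_n>0$.
\end{lem}
\begin{proof}
Put $M_n=N_n(\bar s_n)>0$. We have $N_n(\bar s_n-1)\le e^{-\beta}M_n$, whereas $M_n-N_n(\bar s_n-1)\to0$ by \eqref{small} and Lemma \ref{stat}. So $M_n\to0$. Lemma \ref{liou} now applies to $h_n=(W_n-W)/M_n$. It gives an excited profile $V$ and a limit $h\ne0$.

Let $j=0$, and suppose that $r_n\to0$. By Lemma \ref{low}, $r_n\le CM_n$, so we may assume that $r_n/M_n\to\nu$. Dividing \eqref{order} by $M_n$, we find in the variables $(\varsigma,\xi)$ of $\cC$
\[
h^+:=h-\nu e^\varsigma\psi_Z\ge0,\qquad \partial_\varsigma^2h^++2\alpha\partial_\varsigma h^++L_Vh^+=0.
\]
Let $\varphi>0$ be the first Dirichlet eigenfunction of $L_V$ on a ball of $\HH$, and $-\Lambda$ its eigenvalue. By Lemma \ref{ell} (iii), $\Lambda>1+2\alpha$ if the ball is large. Let $A(\varsigma)$ be a mollification of $\int h^+\varphi\,d\xi$. As $h^+\ge0$ and the outward derivative of $\varphi$ is nonpositive, Green's formula gives
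\[
A''+2\alpha A'\ge\Lambda A,\qquad\text{while}\qquad 0\le A\le C(e^{\beta\varsigma}+e^\varsigma).
\]
The roots of $\lambda^2+2\alpha\lambda=\Lambda$ satisfy $\lambda_-<0$ and $\lambda_+>1$. For $\delta>0$, the function $A-\delta(e^{\lambda_-\varsigma}+e^{\lambda_+\varsigma})$ tends to $-\infty$ at both ends and cannot have a positive maximum. Hence $A=0$, and $h^+=0$. Then $h=\nu e^\varsigma\psi_Z$, and $\beta<1$ forces $h=0$, a contradiction.
\end{proof}

\subsection{Points which are not pure}

\begin{prop}\label{impure}
For $j=0$, the set of $z=(X,\e)$ such that $X$ is not pure has one-dimensional Hausdorff measure zero in $\R^4$.
\end{prop}
\begin{proof}
Fix $\beta<1$ close to $1$, and such a point $z$. Call $z'$ an \emph{$\eta$-neighbor} of $z$ if $0<|z'-z|\le\eta$ and $\Theta(z')\ge\Theta(z)-\eta$. To a neighbor we associate $N$, $s^*=-\log|z'-z|$ and $\bar s$ as above. By upper semicontinuity, a sequence of $\eta_n$-neighbors with $\eta_n\to0$ satisfies \eqref{seq}. We show that $s^*$ can only take a small proportion of all values. The number $\eta>0$ depends on $z$ and will be decreased finitely many times.

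\medskip
{\it Step 1: Uniform versions of the lemmas.} By Lemma \ref{max} and \eqref{rn}, arguing by contradiction, there is $\delta>0$ such that the closed set $\cE=\{s\mid\Xi(s)\ge\delta\}$ is unbounded, and such that every $\delta$-neighbor with $\bar s\ge1/\delta$ satisfies
\begin{equation}\label{u1}
\bar s\in\cE\quad\text{and}\quad\bar s+\sqrt{\bar s}>s^*.
\end{equation}
Every sequence of times of $\cE$ tending to infinity produces an excited profile. So Lemma \ref{low} and \eqref{rn} give $c>0$ such that, for $\eta$ small and all large $s'\in\cE$ with $s'+\sqrt{s'}\le s^*$,
\begin{equation}\label{u2}
e^{-\beta\bar s}N(\bar s)\ge\max_{|s-s'|\le1}e^{-\beta s}N(s)\ge c\,e^{(1-\beta)s'-s^*}.
\end{equation}
Since $\cE$ is unbounded and $N\le Ce^{-s^*}$ on bounded intervals, \eqref{u2} shows that $\bar s\to\infty$ as $\eta\to0$. We may thus assume that \eqref{u1} holds for all $\eta$-neighbors.

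\medskip
{\it Step 2: Values of $s^*$ far from $\cE$.} Suppose that $\dist(s^*,\cE)>\sqrt{s^*}$, and let $(s',s'')$ be the component of the complement of $\cE$ containing $s^*$. By \eqref{u1}, $\bar s\ge s''$. As $N$ is bounded, \eqref{u2} gives
\begin{equation}\label{gap}
s'+\beta(s''-s')-C\le s^*\le s''.
\end{equation}
The number of components in $[0,S]$ which contain such a value $s^*$ is $O(\sqrt S)$.

\medskip
{\it Step 3: Values of $s^*$ close to $\cE$.} Let $I(s)=[s-2\sqrt s,s+2\sqrt s]$. We claim that, for $\eta$ small,
\begin{equation}\label{noisy}
\dist(s^*,\cE)\le\sqrt{s^*}\quad\Longrightarrow\quad\int_{I(s^*)}\|W_s\|_2>\eta.
\end{equation}
Otherwise, there is a sequence \eqref{seq} such that $I_n=I(s_n^*)$ meets $\cE$, and such that the oscillation of $W$ on $I_n$ tends to $0$ in $L^2$. All sequences of times in $I_n$ then have the same profiles, with the same frames, and one of these profiles is excited.

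For any excited profile, let $s_n'$ be the time at which $r_n=1$. By \eqref{rn}, $s_n'=s_n^*+o(\sqrt{s_n^*})$. Lemma \ref{low} gives
\begin{equation}\label{u3}
N_n(\bar s_n)\ge c\,e^{\beta(\bar s_n-s_n')}.
\end{equation}
Hence $\bar s_n\le s_n'+C$, and with \eqref{u1} we get $\bar s_n\in I_n$. We may therefore apply \eqref{u3} to the profile given by Lemma \ref{max}. For this profile, $r_n\ge c$ at time $\bar s_n$, which means that $s_n'\le\bar s_n+C$. Thus $N_n(\bar s_n)\ge c$, contrary to Lemma \ref{max}. This proves \eqref{noisy}.

By the Cauchy--Schwarz inequality,
\[
\sum_{M\le l\le2M}\Big(\int_{l-3\sqrt l}^{l+3\sqrt l}\|W_s\|_2\Big)^2\le CM\int_{M/2}^\infty\|W_s\|_2^2=o(M).
\]
So the integer parts of the values $s^*$ in \eqref{noisy} have density zero.

\medskip
{\it Step 4: Covering.} Take for $M$ the integer part of a large element of $\cE$. By \eqref{gap} and Step 3, we have proved the following: for infinitely many $M$, at most $2(1-\beta)M$ integers $l<M$ are such that $z$ has an $\eta$-neighbor at a distance in $(e^{-l-1},e^{-l}]$.

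Split the set of the statement into countably many pieces $A$ of diameter at most $1$, on which the same $\eta$ works and any two points are $\eta$-neighbors of each other. For $\mathcal J\subset\{0,\dots,M-1\}$, let $A_{\mathcal J}$ be the set of $z\in A$ such that $|z'-z|\notin(e^{-l-1},e^{-l}]$ for all $z'\in A$ and all $l<M$ outside $\mathcal J$.

A subset of $A_{\mathcal J}$ of diameter at most $e^{-l}$ has in fact diameter at most $e^{-l-1}$ if $l\notin\mathcal J$. If $l\in\mathcal J$, it can be split into $C_0$ sets of diameter at most $e^{-l-1}$, where $C_0$ is an absolute constant. So $A_{\mathcal J}$ is covered by $C_0^{|\mathcal J|}$ sets of diameter at most $e^{-M}$. If $\beta$ is close enough to $1$, the union $A^M$ of the $A_{\mathcal J}$ with $|\mathcal J|\le2(1-\beta)M$ is covered by $e^{M/2}$ such sets. Every point of $A$ belongs to infinitely many $A^M$, and $\sum_Me^{M/2}e^{-M}<\infty$. Hence $A$ has measure zero.
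\end{proof}

\begin{nb}
In particular, excited profiles cannot occur all along a segment. This is at variance with the description of the bisectrices in \cite[Theorem 1 (C)(iii)]{MZ18}. The obstruction can be seen directly, for any data. The restriction of $\Theta$ to a segment is upper semicontinuous, so it has a point of continuity $x$. Choose $x_n$ on the segment with $|x_n-x|=e^{-s_n}$. By \eqref{small} and \eqref{dens}, a nonzero limit of $w_x(s_n)$ is self-similar with respect to two different vertices. It is then invariant under a translation, hence a soliton. Nothing from \cite{MZ18} is used in this paper.
\end{nb}

\subsection{Pure points with at least three solitons}

\begin{lem}[Transversality]\label{trans}
Let $X$ be pure with $k\ge3$ solitons.

(i) The vectors $Z$ such that $\partial_Zu$ is slow form a space of dimension at most $1$.

(ii) There is $j\ge0$ such that $v_j+\partial_Zu$ is not slow, for any $Z\in\R^3$.
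\end{lem}
\begin{proof}
Given $s_n\to\infty$, we use \eqref{resc} with $g_no=\xi_i(s_n)$. The limit is $\sigma_i\kappa_0(-t)^{-a}$, and the time component of $g_n^{-1}Z$ is $-\langle Z,\xi_i\rangle$. If $v$ is slow, then
\begin{equation}\label{slow}
\xi_i^0\,\lambda_n^{a+1}v(X+\lambda_ng_n\,\cdot)=O(e^{-s_n/2})\quad\text{in }L^2_{loc}(\cC).
\end{equation}

(i) Let $\partial_Zu$ be slow, with $Z\ne0$. Since $|g_n^{-1}Z|\ge|Z|/(2\xi_i^0)$, \eqref{slow} shows that the derivative of $\tilde u_n$ along the unit vector $g_n^{-1}Z/|g_n^{-1}Z|$ tends to $0$. So the time component of this vector tends to $0$. Now $|g_n^{-1}Z|^2=\langle Z,Z\rangle+2\langle Z,\xi_i\rangle^2$. Hence $Z$ is space-like and $\langle Z,\xi_i(s)\rangle\to0$ for all $i$. If this held on a plane, all the $\xi_i$ would converge to the unit normal of that plane. This is impossible.

(ii) {\it Case $k=3$.} We take $j=0$. Suppose that $v_0+\partial_Zu$ is slow. By Lemma \ref{comp}, it is at least $\partial_Zu+\sigma_ic_2\partial_tu$. We rescale this inequality and divide by $\xi_i^0$. The vectors $g_n^{-1}Z/\xi_i^0$ and $g_n^{-1}o/\xi_i^0$ are bounded, and the second has time component $1$. In the limit, \eqref{slow} gives
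\[
\liminf_{s\to\infty}\ \sigma_i\,\frac{\langle Z,\xi_i(s)\rangle}{\xi_i^0(s)}\ge c_2,\qquad i=1,2,3.
\]
The function $\langle Z,\xi\rangle/\xi^0$ is affine in $y$, hence monotone along geodesics, and it is Lipschitz on $\HH$. We have reached a contradiction with Lemma \ref{three}.

{\it Case $k\ge4$.} If (ii) fails, the span $\mathcal V$ of the $v_j$ has dimension at most $3$ modulo slow solutions. Take $s_n\to\infty$, freeze $\xi_i=\xi_i(s_n)$, and let
\[
h_i^*(s,\xi)=e^{s-s_n}\frac{\xi^0}{\xi_i^0}\cosh^{-a-1}\dist(\xi,\xi_i).
\]
As in Lemma \ref{liou}, $\cP h_i^*=pQ_{\xi_i}^{p-1}h_i^*$. Moreover, $h_i^*$ and its gradient are bounded by $Ce^{s-s_n}Q_{\xi_i}$, and $\tn{h_i^*}\ge ce^{s-s_n}$. In particular, the $h_i^*$ are almost orthogonal.

Any $H^1\times L^2$ data on the section $s=s_n$ of the cone are reached from some data at $t=0$. To see this, extend them to $\R^2$ and solve \eqref{lin} backward, with the potential set to $0$ outside the cone. By the choice of the $e_j$, there are thus $v^{i,n}\in\mathcal V$ with $\tn{(\tau^av^{i,n}-h_i^*)(s_n)}\le1/n$. Since $k\ge4$, some combination $v^n=\sum_i\nu_i^nv^{i,n}$ with $|\nu^n|=1$ is slow. Let $h_n=\tau^av^n$.

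By \eqref{damp} and Gronwall's lemma, $\tn{(h_n-\sum\nu_i^nh_i^*)(s_n+s)}\to0$ locally uniformly for $s\ge0$. So $\tn{h_n(s_n+s)}$ is comparable to $e^s$ on longer and longer intervals. As $v^n$ is slow, $e^{-3s/4}\tn{h_n(s)}$ attains its maximum over $[s_n,\infty)$, at a time $s_n'$ such that $s_n'-s_n\to\infty$. Lemma \ref{liou} then gives an excited profile, although $X$ is pure.
\end{proof}

Let $\mathcal B_j$ be the set of pairs $(X,(\e_l)_l)$ such that $X$ is pure with $k\ge3$ solitons and satisfies Lemma \ref{trans} (ii) with the index $j$.

\begin{prop}\label{pure}
When the other parameters are fixed, the values of $\e_j$ which occur in $\mathcal B_j$ form a null set.
\end{prop}
\begin{proof}
Let $A\subset\R^4$ be the corresponding set of points $(X,\e)$, and let $z\in A$. Take a sequence \eqref{seq} and $\beta=\frac12$. By Lemma \ref{max}, $\bar s_n$ is bounded. Hence $N_n(s)\le Ce^{s/2-s_n^*}$ for all $s\ge s_0$, and the limit in \eqref{deriv} is slow. By Lemma \ref{trans}, $\nu=0$ and $Z$ lies on a line which depends only on $z$.

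Consequently, for any $\delta>0$, we can split $A$ into countably many pieces, such that all chords of a piece make an angle at most $\delta$ with a fixed line of the hyperplane $\{\e=0\}$. For $\delta=\frac1{10}$, each piece lies on a Lipschitz graph over its line. Splitting these pieces again with $\delta\to0$, we see that the Lipschitz function $\e$ on such a graph has derivative $0$ at almost every point of the piece. The image of the piece by $\e$ is therefore null.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dense}]
Let $\mathcal B$ be the set of pairs $(X,(\e_l)_l)$ such that $X$ is not pure. The sets $\mathcal B$ and $\mathcal B_j$ are Borel. Indeed, $\Theta$ is semicontinuous, $W(s)$ is continuous in the pair, and for each $C$ the following condition is closed: there is $|Z|\le C$ such that $\tn{\tau^a(v_j+\partial_Zu)(s)}\le Ce^{s/2}$ for $s\ge C$. The projections of these sets on $[-1,1]^{\mathbb N}$ are analytic, hence measurable. They are null by Fubini's theorem and Propositions \ref{impure} and \ref{pure}. Outside their union, all blow-up points under consideration are pure with $k\le2$, by Lemma \ref{trans}. Proposition \ref{trap} shows that the data are then in $\cG_R$.
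\end{proof}

\section{Geometry and stability of the blow-up surface}\label{s5}
We prove here Theorem \ref{th2}, then Theorem \ref{th1} and Corollary \ref{cor}. Recall that $n_\pm=(1,\omega_\pm)$.

\begin{lem}[Blow-up points near a one-soliton or two-soliton point]\label{geo}
Let $k\in\{1,2\}$. Let $X_n\in\Gamma_{U_n}$ and $X\in\Gamma_U$ be $k$-soliton points, with $(X_n,U_n)\to(X,U)$. Let $Y_n\in\Gamma_{U_n}$ satisfy $0<r_n=|Y_n-X_n|\to0$ and $(Y_n-X_n)/r_n\to Z$. Denote by $d$ or $\omega_\pm$ the parameters of $X$.

(i) If $k=1$, then $\langle Z,(1,d)\rangle=0$.

(ii) If $k=2$, then $\min_\pm\langle Z,n_\pm\rangle=0$.

(iii) If $k=2$ and $\langle Z,n_\mp\rangle>0$, then for large $n$, $Y_n$ is a one-soliton point with sign $\pm1$, and its parameter tends to $\omega_\pm$.
\end{lem}
\begin{proof}
By Corollary \ref{pers}, the expansions of Proposition \ref{trap} hold at $X_n$ uniformly in $n$, with converging parameters. Let $W_n$ and $E_n$ refer to the vertex $Y_n$. By continuity at fixed times and monotonicity,
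\begin{equation}\label{budget}
E_0\le E_n(s_n)\le kE_0+o(1)\quad\text{whenever }s_n\to\infty.
\end{equation}
By \eqref{dens}, the dissipation in a region of space-time can be computed after rescaling. On compact subsets of the cone, it is lower semicontinuous when the vertices converge and the solutions converge in $L^2_{loc}$.

\medskip
(i) After rescaling by $r_n$ around $X_n$, the solutions converge in $\cC$ to a nonzero multiple of $(-t+d\cdot x)^{-a}$. By \eqref{budget}, this limit has no dissipation with respect to the vertex $Z$. As it is self-similar with respect to $0$, its derivative along $Z$ vanishes on the intersection of the two cones. This is (i).

\medskip
(ii) {\it Step 1: The products are nonnegative.} Suppose for instance that $\langle Z,n_+\rangle<0$. Fix a large $M$, and let $e^{-s_n}=Mr_n$. Let $\Omega_n$ be the set of points $X_n-\tau\xi$ such that $s\in[s_n,s_n+1]$ and $\xi$ is within distance $1$ of the center of the positive soliton. Then $\int_{\Omega_n}\tau_{X_n}^{2\alpha}|u_n|^{p+1}\ge c$.

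For $P\in\Omega_n$, we have $\tau_{X_n}=o(r_n)$ and $Y_n-P=r_n(Z+M'n_++o(1))$, where $M/3\le M'\le M$. The vector $Z+M'n_+$ is time-like and future-directed. Hence $\tau_{Y_n}$ and $Y_n^0-t$ are comparable to $r_n$ on $\Omega_n$. It follows that $\int_{\Omega_n}\tau_{Y_n}^{2\alpha}|u_n|^{p+1}\to\infty$, contrary to Lemma \ref{stat} at $Y_n$.

\medskip
{\it Step 2: Loss of a soliton.} Suppose that $\langle Z,n_-\rangle>0$. Let $\xi_\pm$ be the centers of the two solitons of $X_n$ at time $|\log r_n|$. The numbers $\xi_\pm^0$ are comparable and tend to infinity like a power of $|\log r_n|$. Also, $\xi_\pm/\xi_\pm^0\to n_\pm$. Set
\[
\lambda_n=\langle Y_n-X_n,\xi_-\rangle,\qquad s_n=-\log(\lambda_n\xi_-^0).
\]
Then $\lambda_n$ is comparable to $r_n\xi_-^0$, and $s_n/|\log r_n|\to1$. By \eqref{zeta}, the centers move by $o(1)$ between the times $s_n$ and $|\log r_n|$. So, if $g_n^\pm o=\xi_\pm$,
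\begin{equation}\label{two}
\lambda_n^au_n(X_n+\lambda_ng_n^\pm\,\cdot)\to\pm\kappa_0(-t)^{-a}\quad\text{in }L^2_{loc}(\cC).
\end{equation}
The rescaled vertices $Z_n^\pm=\lambda_n^{-1}(g_n^\pm)^{-1}(Y_n-X_n)$ satisfy $\langle Z_n^\pm,Z_n^\pm\rangle\to0$, and $Z_n^-$ has time component $-1$. Thus $Z_n^-$ converges to a point of $\partial\cC$, whose backward cone is contained in $\cC$. With respect to this vertex, the limit in \eqref{two} reads $w=-\kappa_0(1+e^s)^{-a}$. Its energy decreases from $E_0$ to $0$.

Therefore, for each $\delta>0$, there is $L$ with the following property for large $n$: the function $W_n$ dissipates at least $E_0-\delta$ during the times $[s_n-L,s_n+L]$, in the region of the points $X_n-\tau\xi$ with $\dist(\xi,\xi_-)\le L$.

If we also had $\langle Z,n_+\rangle>0$, the same would hold near $\xi_+$, in a disjoint region. The total loss $2E_0-2\delta$ would contradict \eqref{budget}. With Step 1, this proves (ii).

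\medskip
(iii) We keep the setting of Step 2, the other case being symmetric. Now $\langle Z,n_+\rangle=0$. The time component of $Z_n^+$ tends to $0$, hence $Z_n^+\to0$. By \eqref{two} and a diagonal argument, there are times $s_n'$ such that $s_n'-s_n\to\infty$ and $W_n(s_n')\circ g_n^+\to Q$ in $L^2_{loc}$. By Step 2 and \eqref{budget}, $E_n(s_n'-4)\to E_0$. So the dissipation after $s_n'-4$ tends to $0$.

Lemma \ref{stat} shows that \eqref{ps} applies to $W_n(s_n')$. By Lemma \ref{ell} (i), there is a single profile, so $\|W_n(s_n')-Q_{\xi_+}\|\to0$. By Proposition \ref{trap} (i), $Y_n$ is a one-soliton point with sign $+1$, whose center is at bounded distance from $\xi_+$. Its parameter thus tends to $\omega_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
(i) The stability and the continuity of $d$ are in Corollary \ref{pers}. Lemma \ref{geo} (i), with $(X_n,U_n)$ constant, shows that $T_U$ is differentiable at $x$ with gradient $d$. As $|d|<1$, the point is non-characteristic.

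\medskip
(ii) Let $\Sigma$ be the set of pairs $(x,U)$ near $(\hat x,\hat U)$ with $\Theta\ge2E_0$. It is relatively closed. By Corollary \ref{pers}, it consists of two-soliton points, with continuous parameters. Lemma \ref{geo} (ii) gives \eqref{wedge} at each of them. Taking $h$ along $-\omega_+$, we see that they are characteristic.

Choose the $x_2$ axis along $\omega_--\omega_+$, evaluated at $(\hat x,\hat U)$. By Lemma \ref{geo} (ii) and (iii), arguing by contradiction, there is $r>0$ such that the following holds for $(x,U)\in\Sigma$, $|x|\le2r$ and $U$ near $\hat U$:
\begin{equation}\label{cone}
\begin{gathered}
\text{if }0<|h|\le4r\text{ and }\pm h_2\ge|h_1|,\\
\text{then }x+h\text{ is a one-soliton point for }U\text{ with sign }\pm1.
\end{gathered}
\end{equation}
In particular, $(0,\pm r)$ is such a point for $\hat U$. By (i), the same is true of $(x_1,\pm r)$ for $|x_1|\le r'$ and $U$ near $\hat U$, if $r'<r$ is small.

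The one-soliton points of each sign form an open set. So each segment $\{x_1\}\times[-r,r]$ contains a point which is not a one-soliton point. If $U\in\cG_R$ with $R$ large, it is a two-soliton point, and the segment meets $\Sigma$. As $\cG_R$ is dense and $\Sigma$ is closed, the segment meets $\Sigma$ for \emph{every} $U$ near $\hat U$.

By \eqref{cone}, the intersection is a single point $(x_1,\Phi_U(x_1))$, and the other points of the segment are one-soliton points with the announced signs. The function $\Phi_U(x_1)$ is continuous in $(x_1,U)$, since $\Sigma$ is closed. By Lemma \ref{geo} (ii) and (iii), every limit direction of chords of the graph at $x$ is orthogonal to $\omega_+-\omega_-$. This vector is continuous in $(x,U)$ and almost vertical. Hence $\Phi_U$ is $C^1$, and $U\mapsto\Phi_U$ is continuous in $C^1$. Finally, the limits of $\nabla T_U$ follow from Lemma \ref{geo} (iii), where we take for $X_n$ the point of the graph with the same coordinate $x_1$ as $Y_n$.
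\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
The density is Proposition \ref{dense}. Let $U\in\cG_R$, $U_n\to U$ and $x_n\to x$, with $|x_n|\le R$ and $T_{U_n}(x_n)\le R$. By Proposition \ref{nd}, $T_U(x)\le R$, so $x$ is a one-soliton or two-soliton point for $U$. By Theorem \ref{th2}, $x_n$ is a one-soliton or two-soliton point for $U_n$ when $n$ is large. By compactness of the ball, $\cG_R$ is open.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first part follows from Theorem \ref{th2}, for $U\in\bigcap_{R\in\mathbb N^*}\cG_R$. For the second part, \cite[Theorem 2]{CZ} provides a one-dimensional solution for which $w_0$ converges, in the one-dimensional energy norm, to a decoupled sum of two solitons. View it as a function of $(x_1,x_2)$, and cut off its data outside a large disc. Since $\int\rho\,dy_2=c(1-y_1^2)^a$, the convergence also holds in $\cH$. The origin is thus pure with two solitons, and Theorem \ref{th2} (ii) shows that $\cS\ne\emptyset$ for all nearby data.
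\end{proof}

\appendix
\section{Modulation near a sum of solitons}\label{app}
We prove Proposition \ref{mod}. Here $o(1)$ denotes a quantity which tends to $0$ with $\delta_0$. Write $Q_i=Q_{\xi_i}$ and $K=\sum\sigma_iQ_i$. For a vector $v$ tangent at $\xi_i$, let $\psi_{i,v}$ be the derivative of $Q_i$ with respect to its center along $v$. Then $L_{Q_i}\psi_{i,v}=0$ and $(Q_i^p,\psi_{i,v})=0$. All covariant derivatives of $Q_i$, in either variable, are $O(Q_i)$. Below, $v$ is a unit vector field which is parallel along $\xi_i(s)$.

\medskip
{\it Step 1: Interaction integrals.} In Fermi coordinates $(\zeta,r)$ along the geodesic through $\xi_i$ and $\xi_j$, we have $\cosh\dist(\cdot,\xi_i)=\cosh r\cosh\zeta$, and the area element is $\cosh r\,dr\,d\zeta$. So, for $b+b'\ge2$,
\[
\int Q_i^bQ_j^{b'}=C_{b+b'}\int_\R\cosh^{-ab}\zeta\,\cosh^{-ab'}(\zeta-\ell_{ij})\,d\zeta.
\]
Let $M_1\ge M_2$ be the two largest of the $Q_i$ at a given point, with $M_2=0$ if $k=1$. For small $\theta$, $M_1^{p-1}M_2^2+M_1M_2^p\le2M_1^{p-\theta}M_2^{1+\theta}$. Hence
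\begin{equation}\label{int}
\int Q_iQ_j\le CF^{3/4}\ \ (i\ne j),\qquad \int M_1^pM_2\le CF,\qquad \int\big(M_1^{p-1}M_2^2+M_1M_2^p\big)\le CF^{1+\theta}.
\end{equation}
Since $|f(K)-\sum\sigma_iQ_i^p|\le CM_1^{p-1}M_2$, we deduce that
\begin{equation}\label{JK}
\|J'(K)\|_{H^{-1}}^2\le CF^{1+\theta},\qquad J(K)=kE_0+O(F).
\end{equation}

Let $m_0=2\alpha\|\psi_{i,v}\|_2^2$. At the origin, $\psi_{i,v}=-a(v\cdot y)Q$, and an integration by parts in $y$ gives $m_0=a^2\kappa_0^2\int\rho\,dy=\frac a{a+1}\int Q^{p+1}$. Set $\mathcal I(\ell_{ij})=\int Q_j^pQ_i$. As $(\cosh^{-a})'(\zeta)=-a2^ae^{-a\zeta}+O(e^{-(a+1)\zeta})$ on $\R$, we find
\begin{equation}\label{I}
\mathcal I'(\ell)=-m_0c_1e^{-a\ell}+O(e^{-(a+1)\ell}),\qquad c_1=(a+1)2^a\,\frac{\int e^{a\zeta}\cosh^{-a-2}\zeta\,d\zeta}{\int\cosh^{-2a-2}\zeta\,d\zeta}.
\end{equation}
The substitution $2x=1+\tanh\zeta$ gives the value in \eqref{zeta}.

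\medskip
{\it Step 2: Choice of the centers.} By Lemma \ref{stat}, $W\in\cU_k(o(1))$ on $I+[-2,2]$. The implicit function theorem gives locally unique centers such that $q=W-K$ is $o(1)$ and
\[
(q,Q_i^{p-1}\psi_{i,v})=0,\quad\text{that is}\quad(q,\psi_{i,v})_{H^1}=0,\qquad\text{for all }i\text{ and }v.
\]
They are $C^1$ functions of $W\in L^2$, so $|\dot\xi_i|+\|q_s\|_2\le C\|W_s\|_2$. In particular, $F$ varies by a bounded factor on $[s-2,s+2]$.

\medskip
{\it Step 3: The remainder.} Write $q=q^-+q^+$, where $q^-$ is the $H^1$ projection of $q$ on the span of the $Q_i$. Let $\mathcal T_i=(-\Delta+m)^{-1}pQ_i^{p-1}$. We have $J''(K)=\mathrm{Id}-\sum\mathcal T_i+o(1)$ in operator norm. The $\mathcal T_i$ are translates of one compact operator. They can be approximated by finite rank spectral truncations, whose ranges are orthogonal up to $o(1)$. Lemma \ref{ell} (ii) then gives $\pm J''(K)(q^\pm,q^\pm)\ge c\|q^\pm\|^2-o(1)\|q\|^2$.

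Set $\tilde q=q^+-q^-$. The cross terms cancel in $J''(K)(q,\tilde q)$, and with \eqref{JK} we obtain
\[
J'(W)\tilde q\ge c\|q\|^2-CF^{1+\theta},\qquad \|\tilde q_s\|_2\le C\|W_s\|_2.
\]
Use \eqref{test} with $V=\chi^2\tilde q$, where $\chi$ equals $1$ on $[s-1,s+1]$ and has support in $(s-2,s+2)$. This gives
\[
\int\chi^2\|q\|^2\le C\int\big(\chi\|q\|\|W_s\|_2+\chi^2\|W_s\|_2^2+\chi^2F^{1+\theta}\big),
\]
and the second estimate in \eqref{mod1} follows. With Lemma \ref{stat}, it implies the pointwise bound on $\|q\|$ in \eqref{mod2}. By \eqref{JK}, $E\le kE_0+C(F+\err)$. Averaging over $[s,s+1]$, we get the bound on $E(s+1)$.

\medskip
{\it Step 4: The force.} Assume for instance that $\sigma_i=1$, and write $W=Q_i+h$. Then
\[
-J'(W)\psi_{i,v}=(\mathcal N,\psi_{i,v}),\qquad \mathcal N=f(Q_i+h)-Q_i^p-pQ_i^{p-1}h.
\]
We claim that
\[
Q_i\Big|\mathcal N-\sum_{j\ne i}\sigma_jQ_j^p\Big|\le C\big(M_1^{p-1}M_2^2+M_1M_2^p+M_1^{p-1}q^2+|q|^{p+1}\big).
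\]
Where $Q_i=M_1$, this follows from $Q_i|\mathcal N|\le C(Q_i^{p-1}h^2+|h|^{p+1})$ and $|h|\le CM_2+|q|$. Where $Q_l=M_1$ with $l\ne i$, it follows from $Q_i\le M_2$ and $|f(W)-\sigma_lQ_l^p|\le C(M_1^{p-1}(M_2+|q|)+|q|^p)$. Now $(Q_j^p,\psi_{i,v})=\mathcal I'(\ell_{ij})\nabla_{\xi_i}\ell_{ij}\cdot v$. By \eqref{int} and \eqref{I}, we get for either sign
\begin{equation}\label{force}
-\sigma_iJ'(W)\psi_{i,v}=m_0\,G_i\cdot v+O(\err).
\end{equation}
Let $\chi\ge0$ have integral $1$ and support in $(s-1,s+1)$. Identity \eqref{test} with $V=\chi\psi_{i,v}$ gives $|\int\chi J'(W)\psi_{i,v}|\le C\cD(s)$. The oscillation of $G_i\cdot v$ on this interval is $O(F\cD)$. So \eqref{force} and Step 3 give the bound on $G_i$ in \eqref{mod2}.

\medskip
{\it Step 5: The equation of motion.} If $\psi$ and $\psi'$ are in the kernel of $L_{Q_i}$, then
\[
((B-2\alpha)\psi,\psi')=\int\nabla\phi\cdot(\psi'\nabla\psi-\psi\nabla\psi')=-\int\phi\,(\psi'\Delta\psi-\psi\Delta\psi')=0.
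\]
Hence $(\psi_{i,v'},B^*\psi_{i,v})=m_0\,v'\cdot v$. Define a tangent vector $\pi_i$ at $\xi_i$ by
\[
m_0\,\pi_i\cdot v=\sigma_i(\mu W_s,\psi_{i,v})+\sigma_i(q,B^*\psi_{i,v}).
\]
Take $V=\psi_{i,v}$ in \eqref{test}, and insert $W_s=\sum_j\sigma_j\psi_{j,\dot\xi_j}+q_s$ in the term containing $B^*$. By \eqref{int} and \eqref{force},
\[
\dot\xi_i+\frac D{ds}\pi_i=G_i+O(\err).
\]
Here $|\pi_i|\le C(\|\sqrt\mu\,W_s\|_2+\|q\|)$, so that $|\pi_i|^2\le C\,\err$ and $|\pi_i|\le C(\cD+F)^\theta$.

Finally, replace $\xi_i$ by $\exp_{\xi_i}\pi_i$. The velocity of the new center is the parallel transport of $\dot\xi_i+\frac D{ds}\pi_i$, up to $O\big(|\pi_i|(|\dot\xi_i|+|\frac D{ds}\pi_i|)\big)=O(\err)$. The forces change by $O(F\max|\pi_i|)$, which is $O(\err)$, and $q$ changes by $O(\max|\pi_i|)$. So the new centers satisfy $\dot\xi_i=G_i+O(\err)$, and the other estimates remain true after decreasing $\theta$. \qed

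\end{document}
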